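\documentclass[a4paper, 12pt]{amsproc}
\usepackage{amssymb,amsthm,amsfonts,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\sgn{\mathrm{sgn}}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\bi{\mathbf i}
\def\bj{\mathbf j}
\def\bv{\mathbf v}
\def\dn{{\downarrow}}

\title[Dimensions of Simple Modules]
{The Order of Magnitude of the Dimensions \\ of Simple Modules of a Symmetric Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\baselineskip=18pt
\begin{abstract}
We prove that every simple module $D$ of a symmetric group $S_n$, in any characteristic $p$, is a composition factor of a Specht module of dimension at most $(\dim D)^{90}$. The exponent can be lowered to $1+o(1)$ as $p\to\infty$, uniformly in $n$. This determines $\log\dim D$ up to an absolute constant factor, and asymptotically for large $p$.
\end{abstract}

\maketitle

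Over an algebraically closed field $F$ of characteristic $p>0$, the symmetric group $S_n$ has one simple module $D^\mu$ for each $p$-regular partition $\mu$ of $n$. If $D^\mu$ is a composition factor of the Specht module $S^\la$, then its dimension is at most $f^\la=\dim S^\la$, a number given by the hook formula. Applications to maximal subgroups and to representation growth call for lower bounds as well.

No general formula for $\dim D^\mu$ is known, however, and even its order of magnitude has been an open problem. For a simple module $D=D^\mu$ write $D\otimes\sgn=D^\nu$ and set
$$m=m(D)=n-\max(\mu_1,\nu_1).$$
In \cite{J4} James finds the asymptotic behaviour of $\dim D$ when $m$ is fixed. Guralnick, Larsen and Tiep prove in \cite{GLT} that $\dim D\ge2^{m/2}$. Kleshchev, Morotti and Tiep improve this, and obtain a bound close to $n^m/m!$ when $m$ is small compared with $n/p$, see \cite{KMT}. These bounds are at most exponential in $n$, whereas $\log\dim D$ can have order $n\log n$.

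In this paper we settle the problem on the logarithmic scale, for all $p$ and $n$ at once. Every simple module $D$ occurs exactly once in some $S^\la$ with
$$\dim D\le f^\la\le(\dim D)^{90}.$$
The exponent may be replaced by $1+o(1)$ if $(\dim D)^{1/m}\to\infty$ (see Theorem 3.1), and also, with no condition on $D$, if $p\to\infty$ (see Theorem 3.2). For $p=2$ no exponent less than $2$ is possible. One may regard these results as a substitute for the Fong--Swan theorem on lifting simple modules, which fails for symmetric groups.

The partition $\la$ is found by means of ladders whose slope is close to $1$; they are studied in Section 2. Section 4 contains some consequences of Theorem 3.1. The proof of Theorem 3.2 needs a finer treatment of the long rows and columns of $\la$ and is given in Section 5.

\section{Residues}

This section fixes notation and lists the standard facts that we use. General references are \cite{J2} and \cite{K}.

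\subsection{}
The node $(x,y)$, $x,y\ge0$, lies in row $x+1$ and column $y+1$. Its residue is $y-x\in\mathbb Z/p$. We write $\la'$ for the transpose of $\la$, $(\rho,\sigma)$ for the partition whose parts are those of $\rho$ followed by those of $\sigma$, and $\sigma+\alpha$ for the partwise sum. Composition multiplicities are denoted by $[M:D]$, and $M\dn$ is the restriction of $M$ to a smaller symmetric group, determined by the context.

\medskip
\noindent(a) We have $[S^\mu:D^\mu]=1$, and $[S^\la:D^\mu]\ne0$ implies $\la\trianglelefteq\mu$. So in the Grothendieck group $[D^\mu]$ is a unique integral combination of the $[S^\nu]$ with $\nu$ $p$-regular, and only $\nu\trianglerighteq\mu$ occur. Also $[S^{\la'}]=[S^\la\otimes\sgn]$.

\medskip
\noindent(b) (Row removal, \cite{J3}.) If $(\rho,\sigma)$ and $(\rho,\xi)$ are partitions of $n$ and the second is $p$-regular, then $[S^{(\rho,\sigma)}:D^{(\rho,\xi)}]=[S^\sigma:D^\xi]$.

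\medskip
\noindent(c) Let $\rho$ have $s$ parts, $1\le s<p$, and let $\xi,\sigma$ be $p$-regular of the same size with $\xi_1,\sigma_1<\rho_s$. Then the coefficient of $[S^{(\rho,\sigma)}]$ in $[D^{(\rho,\xi)}]$ equals that of $[S^\sigma]$ in $[D^\xi]$.

\medskip
\noindent(d) If $\sigma$ and $\alpha$ are $p$-regular, then $[D^{\sigma+\alpha}\dn:D^\sigma]\ge\dim D^\alpha$.

\medskip
Here are the reasons for (c) and (d). The partitions between $(\rho,\xi)$ and $(\rho,\sigma)$ in the dominance order are the $(\rho,\zeta)$ with $\zeta$ between $\xi$ and $\sigma$. By (b), the two coefficients in (c) are therefore obtained by inverting the same unitriangular matrix. For (d), induce the projective cover of $D^\sigma\boxtimes D^\alpha$ from the Young subgroup. By (a) and the Littlewood--Richardson rule, its ordinary character has the constituent labelled by $\sigma+\alpha$, and this label dominates all the others. So the projective cover of $D^{\sigma+\alpha}$ is a summand, and (d) follows from Frobenius reciprocity.

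\subsection{}
Let $M$ be an $FS_n$-module and $\bv$ a word of length $k$ in the alphabet $\mathbb Z/p$. Denote by $e_\bv M$ the simultaneous generalized eigenspace of the last $k$ Jucys--Murphy elements with eigenvalues $\bv$. The functors $e_\bv$ are exact, and $M\dn=\bigoplus_\bv e_\bv M$ as $FS_{n-k}$-modules. We have $e_\bv(M\otimes\sgn)\cong(e_{-\bv}M)\otimes\sgn$.

\medskip
\noindent(a) We have $[e_\bv S^\nu]=\sum_\sigma N(\nu/\sigma,\bv)[S^\sigma]$, where $N(\nu/\sigma,\bv)$ is the number of standard tableaux of shape $\nu/\sigma$ with residue sequence $\bv$.

\medskip
\noindent(b) The class $[e_\bv M]$ does not change when two consecutive letters of $\bv$ whose difference is not $\pm1$ are exchanged.

\medskip
\noindent(c) Let $X,Y$ be composition factors of $S^\nu,S^\sigma$, where $\sigma\subseteq\nu$. If $[e_\bv X:Y]\ne0$, then $\bv$ is an arrangement of the residues of $\nu/\sigma$.

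\medskip
Statement (b) follows from (a) and 1.1(a). Statement (c) holds because a simple module determines the multiset of residues of any partition in whose Specht module it occurs.

\section{Ladders of arbitrary slope}

In this section we attach a simple module to each partition and bound its dimension from below. We fix positive integers $a,b$ with $a+b=p$. For $a=1$ the construction is the ladder method of James \cite{J1} and of Lascoux, Leclerc and Thibon \cite{LLT}. Ladders of other slopes were introduced by Millan Berdasco and developed by Fayers, see \cite{F}. We include proofs of the triangularity statements in the form that we need.

\subsection{}
The {\it height} of the node $(x,y)$ is $ax+by$. A node of height $h$ has residue $h/b$. The {\it profile} of a partition $\la$ is the sequence $H=(L_h)_{h\ge0}$, where $L_h$ is the number of its nodes of height $h$. Let $\|\la\|=\sum hL_h$.

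\medskip
\noindent(a) The number of profiles of partitions of $n$ equals the number of simple $FS_n$-modules.

\medskip
This follows from two known results. Grade $\mathbb C[X,Y]$ by $\deg X=a$, $\deg Y=b$, and let $Z_n$ be the variety of homogeneous ideals of codimension $n$. Passing to initial ideals, we see that the Hilbert functions of their quotients are exactly the profiles. By Evain \cite{E}, the ideals with a given Hilbert function form an irreducible variety. So the profiles index the connected components of $Z_n$. By Buryak and Feigin \cite{BF}, since $a$ and $b$ are coprime,
$$\sum_{n,j}\dim H_{2j}(Z_n,\mathbb Q)\,q^jz^n=\prod_{p\nmid i}\frac1{1-z^i}\prod_{i\ge1}\frac1{1-qz^{pi}}.$$
Putting $q=0$ gives the number of $p$-regular classes of $S_n$, as required.

\subsection{}
Let $H=(L_h)$ be the profile of $\la$, and let $|\sigma|=|\la|$. An {\it $H$-chain} for $\sigma$ is a way of building $\sigma$ from the empty diagram in steps $h=0,1,2,\ldots$. At step $h$ we add $L_h$ nodes, all of residue $h/b$, and after each step we must have a Young diagram.

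\medskip
\noindent(a) A node added at step $h$ has height at most $h$ and congruent to $h$ modulo $p$.

\medskip
The congruence is clear, and so is the inequality for $(0,0)$. Any other node has a neighbour, above it or to its left, which has a different residue and so was added at an earlier step. By induction the height of the node is less than $h+\max(a,b)<h+p$, and the congruence gives the inequality. Summing over the nodes we get

\medskip
\noindent(b) If $\sigma$ has an $H$-chain, then $\|\sigma\|\le\|\la\|$, with equality only if $\sigma$ has profile $H$. A partition of profile $H$ has exactly one $H$-chain, in which each node is added at the step equal to its height.

\medskip
Let $\bi(H)$ be the word consisting of $L_h$ letters $h/b$, for $h=0,1,\ldots$ in turn, and set
$$\theta_H(M)=\dim e_{\bi(H)}M\Big/\prod_hL_h!\,.$$
Nodes of equal residue are not adjacent, so by 1.2(a) the number of $H$-chains for $\sigma$ is $\theta_H(S^\sigma)$. By 1.1(a), $\theta_H(M)$ is a non-negative integer for every $M$.

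\begin{lemma}
Let $\la$ have profile $H$. Then $S^\la$ has exactly one composition factor $E(\la)$ on which $\theta_H$ is nonzero, and $[S^\la:E(\la)]=\theta_H(E(\la))=1$. Every simple module is of the form $E(\la)$.
\end{lemma}

\begin{proof}
The first assertion holds because $\theta_H(S^\la)=1$. Choose one partition for each profile and order these by $\|\cdot\|$. By 2.2(b), the matrix $(\theta_H(S^\la))_{\la,H}$ is unitriangular. It is the product of $([S^\la:D])_{\la,D}$ and $(\theta_H(D))_{D,H}$. Both factors are square by 2.1(a), hence nonsingular. So there are bijections $\la\mapsto D_\la$ and $H\mapsto D_H$ onto the set of simple modules with $[S^\la:D_\la]\ne0$ and $\theta_H(D_H)\ne0$. If $D_\la=D_H$, then $\theta_H(S^\la)\ne0$. The only permutation supported on a triangular matrix is the identity. Thus $D_\la=D_H$ precisely when $\la$ has profile $H$, and $D_\la=E(\la)$.
\end{proof}

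Transposition shows that $E(\la)\otimes\sgn$ is the module $E(\la')$ formed with $(b,a)$ in place of $(a,b)$.

\subsection{}
A {\it window} is an interval of at most $\min(a,b)$ integers. We say that a node lies in a window if its height does.

\begin{lemma}
Suppose that a window contains the greatest height of a node of $\la$. Let $\la^-$ be obtained by deleting the $A$ nodes of $\la$ in this window. Then $[E(\la)\dn:E(\la^-)]\ge A!$. Consequently, if $\mathbb Z$ is divided into windows $W$ and $\la$ has $A_W$ nodes in $W$, then
$$\dim E(\la)\ge\prod_WA_W!\,.$$
\end{lemma}

\begin{proof}
Let $H,H^-$ be the profiles of $\la,\la^-$, and write $\bi(H)=\bi(H^-)\bv$. Then $\theta_{H^-}(e_\bv E(\la))=\prod L_h!$, where $h$ runs over the window. Let $Z$ be a composition factor of $e_\bv E(\la)$ with $\theta_{H^-}(Z)\ne0$. By 1.2(a), $Z$ occurs in some $S^\sigma$ with $N(\la/\sigma,\bv)\ne0$. This $\sigma$ has an $H^-$-chain, which extends to an $H$-chain for $\la$. By 2.2(b) we get $\sigma=\la^-$, so $Z=E(\la^-)$. Thus $[e_\bv E(\la):E(\la^-)]=\prod L_h!$.

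Two different integers in a window do not differ by $0$ or $\pm b$ modulo $p$. So the corresponding residues are distinct and do not differ by $\pm1$. By 1.2(b), each of the $A!/\prod L_h!$ arrangements of $\bv$ gives the same multiplicity. This proves the first assertion, and the second follows by induction.
\end{proof}

\subsection{}
We compare both $f^\la$ and the bound of Lemma 2.2 with
$$R(\la)=\prod_{w\in\la}r(w),\qquad r(x,y)=\min(x,y)+1.$$
This is an instance of estimating a number of linear extensions by chains and antichains, compare \cite{BP}.

\begin{lemma}
Let $\la$ be a partition of $n$.

{\rm(a)} For $0<\ep\le1$ we have $f^\la\le(4/\ep)^nR(\la)^{1+\ep}$.

{\rm(b)} Let $a\le b$ and $q=\lceil b/a\rceil$. If $\la$ has $A_k$ nodes in the window $[ka,(k+1)a)$, then $\prod_kA_k!\ge R(\la)/(3q)^n$.
\end{lemma}

\begin{proof}
(a) The nodes $w$ with $r(w)=r$ form a segment of a row together with a segment of a column. A standard tableau is determined by the sets of entries in these segments. So $f^\la$ is at most the multinomial coefficient of their lengths. Give each of the two segments with index $r$ the weight $(\ep/4)r^{-1-\ep}$. The sum of all weights is at most $(\ep/2)(1+1/\ep)\le1$, and (a) follows from the multinomial theorem.

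(b) The node $(x,y)$ lies in the window with $k=x+\lfloor by/a\rfloor$. Let $A(w)$ be the number of nodes of $\la$ in the window of $w$. Suppose that $(x,y)\in\la$ with $x,y\ge i\ge0$, and let $w=(x-i,y)$. For $0\le j\le i/q$, the window of $w$ contains a node $(x',y-j)$ with $x-i\le x'\le x-i+qj\le x$, and this node belongs to $\la$. Hence $qA(w)\ge i+1$.

So for every $i$ there are at least as many nodes with $qA(w)>i$ as with $r(w)>i$. It follows that $\prod_wqA(w)\ge R(\la)$. Now use $A!\ge(A/3)^A$.
\end{proof}

Unless otherwise stated, from now on we take $a=\lfloor p/2\rfloor$, $b=\lceil p/2\rceil$ and the windows of Lemma 2.3(b). Then $q\le2$. For a partition $\la$ of $n$ and $0<\ep\le1$, the lemmas give

\medskip
\noindent(a) $\dim E(\la)\ge R(\la)/6^n$, and hence $f^\la\le(144/\ep)^n(\dim E(\la))^{1+\ep}$.

\section{Main results}

We come to the two theorems announced in the introduction.

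\begin{theorem}
Let $D$ be a simple $FS_n$-module and $m=m(D)$. There is a partition $\la$ of $n$ with $[S^\la:D]=1$ such that
$$f^\la\le(144/\ep)^{6m}(\dim D)^{1+\ep}\qquad\text{for all }0<\ep\le1,$$
and such that $f^\la\le(\dim D)^{90}$.
\end{theorem}

\begin{proof}
If $m=0$, or if $n\le4$ (so that $S_n$ is solvable), then $D$ is isomorphic to a Specht module and there is nothing to prove. Assume $m\ge1$ and $n\ge5$.

If $m>n/6$, choose $\la$ with $D=E(\la)$. The first inequality follows from 2.4(a).

Let $m\le n/6$. Tensoring with $\sgn$ if necessary, we may assume $D=D^{(n-m,\xi)}$. Choose $\kappa$ with $D^\xi=E(\kappa)$ and put $\la=(n-m,\kappa)$. Then $[S^\la:D]=1$ by 1.1(b). We have $\lfloor(n-2m)/2\rfloor\ge n/4$, so Lemma 3.3 below gives
$$\dim D\ge(n/4m)^m\dim D^\xi.\eqno(*)$$
Since $f^\la\le\binom nmf^\kappa\le(3n/m)^mf^\kappa$, we get from 2.4(a), applied to $\kappa$, that
$$f^\la\le12^m(144/\ep)^m(\dim D)^{1+\ep}.$$
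Thus the first inequality holds in this case too.

By \cite[Theorem 5.1]{GLT}, $\dim D\ge2^{m/2}$ for $n\ge5$. Take $\ep=1$ and note that $144^6<2^{44}$. This gives $f^\la\le(\dim D)^{88+2}$.
\end{proof}

{\bf Remark:} If $(\dim D)^{1/m}\to\infty$, we may let $\ep$ tend slowly to $0$ and obtain $\log f^\la\sim\log\dim D$, whatever the characteristic. The next theorem, proved in Section 5, says that for large $p$ no hypothesis on $D$ is needed.

\begin{theorem}
For every $\ep>0$ there is $p_0$ with the following property. If $p\ge p_0$, then for every $n$ and every simple $FS_n$-module $D$ there is a partition $\la$ with $[S^\la:D]=1$ and $f^\la\le(\dim D)^{1+\ep}$.
\end{theorem}

It remains to prove the lemma used for $(*)$. It is an effective form of the lower bound in James's asymptotic formula \cite{J4}, and is close in spirit to the first bound of \cite{KMT}.

\begin{lemma}
Let $\xi$ be a $p$-regular partition of $m$ and let $N>m$. Then
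$$\dim D^{(N,\xi)}\ge\binom{\lfloor(N-m)/2\rfloor}{m}\dim D^\xi.$$
\end{lemma}

\begin{proof}
Let $\bj=(j_1,\ldots,j_m)$ be a word. Choose integers $m<t_1<\cdots<t_m\le N$ with $t_k\not\equiv j_k-1$. Of two consecutive integers at least one is allowed for $t_k$, so the number of choices is at least the binomial coefficient in the lemma. Form a word $\bi$ from $(0,1,\ldots,N-1)$ by inserting $j_k-1$ directly after the $t_k$-th letter, for each $k$. Reading $\bi$ from the left, we can recover $\bj$ and the $t_k$.

Divide $\bi$ into $N$ blocks, each consisting of an original letter and the letter, if any, inserted after it. Consider a standard tableau of shape $\nu$ with residue sequence $\bi$. Since $j_k-1\not\equiv t_k$, no block contributes two nodes to the first row. So $\nu_1\le N$.

If $\nu=(N,\sigma)$, each block contributes one node to the first row. The other entries form a standard tableau of shape $\sigma$ with residue sequence $\bj$. Every such tableau arises, because the first $m$ nodes of the first row are filled before any inserted letter is read. It arises $2^c$ times, where $c$ is the number of blocks consisting of two equal letters. Thus $\dim e_\bi S^{(N,\sigma)}=2^c\dim e_\bj S^\sigma$. By 1.1(a) and 1.1(c),
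$$\dim e_\bi D^{(N,\xi)}=2^c\dim e_\bj D^\xi.$$
Summing over $\bj$ and the $t_k$ proves the lemma.
\end{proof}

\section{Some consequences}

The estimates of Section 2 give the size of a simple module by a formula which does not involve $p$. Let $D=E(\la)$. By 2.2(b), $\la$ maximizes $\|\cdot\|$ among the partitions whose Specht module contains $D$. For $0<\ep\le1$ we have
$$\log R(\la)-n\log6\ \le\ \log\dim D\ \le\ (1+\ep)\log R(\la)+n\log(4/\ep).$$
In particular, suppose $\dim D\le K^n$. Then for every $k\ge1$, at most $n\log(6K)/\log(k+1)$ nodes of $\la$ lie outside its first $k$ rows and first $k$ columns. So, as in characteristic $0$, modules of exponential dimension come from diagrams which are nearly contained in a hook of bounded width.

For a fixed prime we can keep the usual labels. Take $a=1$ and $b=p-1$. Distinct $p$-regular partitions then have distinct profiles \cite{J1}, so they may serve as the chosen partitions in the proof of Lemma 2.1. Hence $\mu\mapsto E(\mu)$ is a bijection from them to the simple modules, and 1.1(a) forces $E(\mu)=D^\mu$. The proof of Theorem 3.1, with $q=p-1$ in Lemma 2.3, now gives
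$$\dim D^\mu\le f^\mu\le(36p^2/\ep)^{6(n-\mu_1)}(\dim D^\mu)^{1+\ep}$$
for every $p$-regular $\mu$ and $0<\ep\le1$. Here the constant must depend on $p$, since for large $n$ the sign module is labelled by a partition with $p-1$ nearly equal parts.

Finally, let $U$ be a simple module of the alternating group $A_n$. It is a constituent of the restriction of a simple $FS_n$-module of dimension at most $2\dim U$. So $U$ occurs in the reduction of an ordinary irreducible character of $A_n$ of degree at most $(2\dim U)^{90}$, and of degree at most $(2\dim U)^{1+\ep}$ if $p\ge p_0$.

\section{Large primes}

We now prove Theorem 3.2. Lemma 2.2 loses a factor exponential in $n$, and we must recover it on the long rows and columns. We do so by shortening these lines in small steps, shuffling the steps for the rows with those for the columns.

\subsection{Three lemmas}
The first lemma lets us ignore the top rows while we remove nodes below them. We write $\bv+s$ for the word obtained by adding $s$ to each letter of $\bv$.

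\begin{lemma}
Let $\rho$ have $s$ parts, $1\le s<p$, and let $\xi,\zeta$ be $p$-regular with $\xi_1,\zeta_1<\rho_s$. Let $\bv$ be a word of length $|\xi|-|\zeta|$, no letter of which differs by $0$ or $\pm1$ from any $\rho_i-i$, $1\le i\le s$. Then
$$[e_\bv D^{(\rho,\xi)}:D^{(\rho,\zeta)}]=[e_{\bv+s}D^\xi:D^\zeta].$$
\end{lemma}

\begin{proof}
Expand both sides by 1.1(a) and 1.2(a). A nonzero term on the left comes from partitions $\nu\trianglerighteq(\rho,\xi)$ and $\nu^-\trianglelefteq(\rho,\zeta)$ with $N(\nu/\nu^-,\bv)\ne0$. Let $i\le s$, and suppose that $\nu$ and $\nu^-$ agree with $\rho$ above row $i$. Then $\nu_i\ge\rho_i\ge\nu^-_i$. If either inequality is strict, $\nu/\nu^-$ has a node of residue $\rho_i-i+1$ or $\rho_i-i$, which is excluded. So $\nu=(\rho,\sigma)$ and $\nu^-=(\rho,\sigma^-)$, with $\sigma^-_1\le\zeta_1<\rho_s$.

As the letter $\rho_s-s-1$ is excluded, we also have $\sigma_1<\rho_s$. For the same reason only Specht modules $S^\sigma$ with $\sigma_1<\rho_s$ contribute on the right. The remaining terms agree by 1.1(b) and 1.1(c).
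\end{proof}

\begin{lemma}
Use any $a,b$ with $a+b=p$ and $a\le2b$. Let $D^\tau=E(\kappa)$, and let $\gamma$ have $t\ge1$ parts, where $p>3t+1$. Assume that $b(\gamma_t-1)>at+h$ for the height $h$ of every node of $\kappa$. Then $\tau_1<\gamma_t$ and $D^{(\gamma,\tau)}=E(\gamma,\kappa)$.
\end{lemma}

\begin{proof}
Let $H$ and $H_0$ be the profiles of $\la=(\gamma,\kappa)$ and $\kappa$. By 2.2(a), a partition $\sigma$ with an $H_0$-chain has $\sigma_1<\gamma_t$. In particular $\tau_1<\gamma_t$.

Let $w$ be the last node of $\la$ in row $i\le t$. A node of $\la$ below row $i$ whose height is at least that of $w$ lies in a row $i+j\le t$, at most $2j$ columns to the left of $w$. So its residue is neither that of $w$ nor one more than that of $w$.

Now let $\nu\trianglerighteq(\gamma,\tau)$ have an $H$-chain. We claim that its first $t$ rows are those of $\gamma$, and that each of their nodes is added at the step equal to its height. Suppose that this holds above row $i$. Then $\nu_i\ge\gamma_i$. Also, the steps at which the remaining nodes are added are the heights of the nodes of $\la$ in row $i$ and below. By the previous paragraph and 2.2(a), the node to the right of $w$ is never added, and $w$ is added at the step equal to its height. Since $b<p$, the same then follows for the nodes to the left of $w$, one after another. This proves the claim.

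Thus $\nu=(\gamma,\sigma)$, and deleting the first $t$ rows gives an $H_0$-chain for $\sigma$. Conversely, by 2.2(a), every $H_0$-chain extends in this way. So $\theta_H(S^{(\gamma,\sigma)})=\theta_{H_0}(S^\sigma)$. By 1.1(c) we get $\theta_H(D^{(\gamma,\tau)})=\theta_{H_0}(D^\tau)=1$. By 1.1(b), $D^{(\gamma,\tau)}$ occurs in $S^\la$, so it is $E(\la)$.
\end{proof}

\begin{lemma}
Let $\la$ have at most $n$ nodes and at most $z$ rows, and write $E(\la)\otimes\sgn=D^\xi$. For every positive integer $N\le p/2$,
$$\xi_1\le z+1+2n/N+(N+1)(1+2n/p).$$
In particular $\xi_1\le z+o(n)$ as $p,n\to\infty$, uniformly in $\la$.
\end{lemma}

\begin{proof}
Let $H$ be the profile of $\la$. Since $E(\la)$ occurs in $S^{\xi'}$, the partition $\xi'$ has an $H$-chain. Its node $(k,0)$, $0\le k<\xi_1$, is added at a step $h_k\ge ak$, and the $h_k$ are strictly increasing. Choose a node $w_k=(x,y)$ of $\la$ of height $h_k$. It has residue $-k$. If $k\ge z+2n/N$, then $y>n/N$, so $w_k$ lies in one of the first $N$ rows.

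Among $N+1$ consecutive such nodes $w_k$, two lie in the same row. In view of their residues they are at least $p-N\ge p/2$ columns apart, so their heights differ by at least $bp/2$. All heights in $\la$ are at most $bn$. Hence there are at most $2n/p$ disjoint groups of $N+1$ consecutive such $k$, and the bound follows.
\end{proof}

\subsection{Proof of Theorem 3.2}
We may assume $\ep\le1$. Suppose that there is a sequence of counterexamples $(p,n,D)$ with $p\to\infty$. Then $n\ge p$ and $m=m(D)>0$. We pass to subsequences freely, and $o(n)$ refers to the limit along the sequence. Put $d=\log\dim D$.

\medskip
\noindent(1) There are constants $\delta,K>0$ with $\delta n\le d\le Kn$.

\medskip
Indeed, Theorem 3.1 with $\ep/2$ in place of $\ep$ shows that a counterexample has $d\le Km$, where $K$ depends only on $\ep$. By $(*)$, the ratio $m/n$ is then bounded away from $0$. Finally $d\ge(m/2)\log2$.

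Next we separate the long rows and columns. Fix a small $\eta>0$ and let $g(i)=i\log(i+2)$. For a non-increasing sequence $c_1,c_2,\ldots\ge0$ with sum at most $1$, define its {\it $\eta$-cut} to be the least $s\ge0$ with $c_{s+1}\le\eta/g(s+1)$. Since $\sum1/g(i)$ diverges, the $\eta$-cut is bounded by a number $s_0\ge1$ depending only on $\eta$. Choose $\eta'>0$ with $3\eta'\le\eta/g(i)-\eta/g(i+1)$ for $1\le i\le s_0$.

Write $D=D^\mu$. We may assume that $\mu_i/n\to c_i$ for every $i$. Let $s$ be the $\eta'$-cut of $(c_i)$, and write $\mu=(\rho,\xi)$, where $\rho$ has $s$ parts. Write $D^\xi\otimes\sgn=D^\pi$. We may assume that $\pi_i/n\to c'_i$ for every $i$. Let $t$ be the $\eta$-cut of $(c'_i)$, and write $\pi=(\gamma,\tau)$, where $\gamma$ has $t$ parts. Choose $\kappa$ with $D^\tau=E(\kappa)$.

By 1.1(a) and 1.1(b), we have $\kappa_1\le\tau_1$ and $[S^{(\gamma,\kappa)'}:D^\xi]=1$. So $(\gamma,\kappa)$ has at most $\xi_1$ rows, and
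$$\la=(\rho,(\gamma,\kappa)')$$
is a partition with $[S^\la:D]=1$. We shall show that $f^\la\le(\dim D)^{1+\ep}$ when $\eta$ is small and $n$ is large. This contradiction will prove the theorem.

Put $u_i=c_i-c_{s+1}$ for $i\le s$ and $u'_i=c'_i-c'_{t+1}-2\eta'$ for $i\le t$. These numbers are positive. Put also $u_{s+1}=u'_{t+1}=0$. Fix a large integer $B$, and define partitions $\alpha,\beta$, with $s$ and $t$ parts respectively, by
$$\alpha_i-\alpha_{i+1}=\lfloor B(u_i-u_{i+1})\rfloor,\qquad\beta_i-\beta_{i+1}=\lfloor B(u'_i-u'_{i+1})\rfloor.$$
For large $p$ we have $\dim D^\alpha=f^\alpha$ and $\dim D^\beta=f^\beta$. Let
$$J=\lfloor n(B-1)/B^2\rfloor,\qquad Q=\binom{|\alpha|+|\beta|}{|\alpha|}f^\alpha f^\beta.$$
We claim that for large $n$

\medskip
\noindent(2) $\dim D\ge Q^JR(\kappa)/6^{|\kappa|}$.

\medskip
For $0\le k\le J$ put $\la^k=(\gamma-k\beta,\kappa)$. If $t\ge1$, then $\gamma-k\beta$ is a partition with last part at least $(c'_{t+1}+2\eta')n$. The heights in $\kappa$ are at most $b(\xi_1+\tau_1)\le b(\eta'+c'_{t+1}+o(1))n$. So Lemma 5.2 gives $E(\la^k)=D^{(\gamma-k\beta,\tau)}$, which is also true if $t=0$. In particular $E(\la^0)=D^\pi$, and by 1.1(d)
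$$[E(\la^k)\dn:E(\la^{k+1})]\ge f^\beta\qquad(k<J).$$
Let $P$ be the product of the numbers $A_W!$ for $\la^J$. Moving $\kappa$ down by $t$ rows takes windows to windows, so $P\ge R(\kappa)/6^{|\kappa|}$ by Lemma 2.3(b). If $s=0$, statement (2) now follows from Lemma 2.2.

Assume $s\ge1$ and put $c^*=c_{s+1}+u_s/(4B)$. Continue the sequence $\la^k$ beyond $k=J$ by deleting the nodes in the highest nonempty window each time. Stop at the first $\la^N$, $N\ge J$, in which all heights are at most $ac^*n$. Each $\la^k$ has at most $\xi_1=c_{s+1}n+o(n)$ rows. So the nodes deleted for $k\ge J$ lie in rows of length at least $(c^*-c_{s+1})n/3$, and each window has at most one node in each row. Hence there is a constant $C$, independent of $n$, such that for all $k<N$ the nodes of $\la^k/\la^{k+1}$ are among the last $C$ nodes of the first $C$ rows of $\la^k$.

Write $E(\la^k)\otimes\sgn=D^{\xi^k}$. By Lemma 5.3, $\xi^k_1\le c_{s+1}n+o(n)$ for all $k$. For $j\le J+o(n)$, the sequence $\rho^j=\rho-j\alpha$ is a partition with last part at least $(c_{s+1}+u_s/(2B))n$. So for these $j$ we have simple modules
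$$Y(j,k)=D^{(\rho^j,\xi^k)},\qquad Y(0,0)=D.$$
Call $(j,k)$ {\it free} if each of the integers $\rho^j_i+\la^k_l$, $i\le s$, $l\le C$, has distance more than $C'=s+|\alpha|+2C+1$ from $p\mathbb Z$. Suppose that $(j,k)$ is free and that $v$ is the residue of a node of $\la^k/\la^{k+1}$. Then $-v-s$ does not differ by $0$ or $\pm1$ from the residue of any node of $\rho^j/\rho^{j+1}$. Starting from $(0,0)$, we make the following moves until $k=N$.

(i) If $(j,k)$ is not free, go to $(j+1,k)$. By 1.1(d), $[Y(j,k)\dn:Y(j+1,k)]\ge f^\alpha\ge1$. This inequality holds for free pairs as well.

(ii) If $(j,k)$ is free and $k\ge J$, go to $(j,k+1)$. By 1.2(c), Lemma 5.1 and Lemma 2.2, $[Y(j,k)\dn:Y(j,k+1)]\ge|\la^k/\la^{k+1}|!$.

(iii) If $(j,k)$ is free and $k<J$, go to $(j+1,k+1)$. By 1.2(c) and Lemma 5.1, the step to $(j,k+1)$ has multiplicity at least $f^\beta$. The step from there to $(j+1,k+1)$ has multiplicity at least $f^\alpha$. By 1.2(c), a letter used in the first step never differs by $0$ or $\pm1$ from a letter used in the second. So by 1.2(b) all shuffles of a word for the first step with a word for the second have the same multiplicity, and all these shuffles are distinct. Hence $[Y(j,k)\dn:Y(j+1,k+1)]\ge Q$.

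Each integer $\rho^j_i+\la^k_l$ lies in $[0,2n]$, never increases, and decreases at every move of type (i). So the number of moves of type (i) is at most $sC(2C'+1)(2n/p+2)=o(n)$. There are $J$ moves of type (iii). Thus $j$ stays in the allowed range, and we arrive at some $Y(j,N)$.

Now exchange $a$ and $b$. Then $D^{\xi^N}$ is $E((\la^N)')$, and Lemma 5.2 identifies $Y(j,N)$ with $E(\rho^j,(\la^N)')$, because $a(\rho^j_s-1)>bs+ac^*n$. Apply Lemma 2.2 with the windows shifted by $bs$. It shows that $\dim Y(j,N)$ is at least the product of the numbers $A_W!$ for $\la^N$. The moves of type (ii) supply the other factors of $P$. So $\dim D\ge Q^JP$, and (2) is proved.

Below, $\omega$ denotes quantities which tend to $0$ with $\eta$ and do not depend on $n$.

\medskip
\noindent(3) $|\kappa|\le\omega n$ for large $n$.

\medskip
The rows and columns of $\kappa$ have length at most $2\eta n$. So at most $4\sqrt\eta\,n$ of its nodes have $r(w)\le\eta^{-1/2}$. By (1) and (2), $\log R(\kappa)\le(K+\log6)n$. So there are at most $(K+\log6)n/\log\eta^{-1/2}$ other nodes. This proves (3).

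For a vector $z$ of non-negative numbers with sum $|z|$, let $\Phi(z)=\sum z_i\log(|z|/z_i)$. By the hook formula and Stirling's formula, $B^{-1}\log Q\to\Phi(u,u')$ as $B\to\infty$. Taking $B$ large, we get from (2) and (3)
$$d\ge n\Phi(u,u')+\log R(\kappa)-\omega n-o(n).$$
A standard $\la$-tableau is determined by the sets of entries in the rows of $\rho$ and in the columns of $\gamma'$, together with its part of shape $\kappa'$. So by Lemma 2.3(a) and (3),
$$\log f^\la\le n\Phi(c_1,\ldots,c_s,c'_1,\ldots,c'_t)+(1+\ep/2)\log R(\kappa)+\omega n+o(n).$$
The two arguments of $\Phi$ differ by a vector $z'$ having $s$ equal entries at most $\eta/g(s)$ and $t$ equal entries at most $\eta/g(t)$. Thus $|z'|\le2\eta$ and $\Phi(z')\le2\eta\log2+2\eta$. By the standard inequality for the entropy of a mixture,
$$\Phi(z+z')\le\Phi(z)+\Phi(z')+\Phi(|z|,|z'|),$$
the second value of $\Phi$ exceeds the first by at most $\omega$. Therefore
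$$\log f^\la\le(1+\ep/2)d+\omega n+o(n).$$
By (1), this is less than $(1+\ep)d$ for small $\eta$ and large $n$. This is the required contradiction. \qed

\subsection{Remarks}
(a) Some restriction on $p$ is necessary in Theorem 3.2. Let $p=2$ and $n=2k$. The basic spin module $D=D^{(k+1,k-1)}$ has dimension $2^{k-1}$, see \cite{B}. If it occurs in $S^\la$, then $\la_1,\la'_1\le k+1$ by 1.1(a). By \cite{GM}, such partitions satisfy $f^\la\ge2^{n-o(n)}$, that is, $f^\la\ge(\dim D)^{2-o(1)}$.

(b) The best exponent valid for all $p$ and $n$ thus lies between $2$ and $90$. We have not determined it, and we have made no effort to reduce the number $90$. Our proof of Theorem 3.2 gives no explicit value of $p_0$.

\end{document}
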